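# Time-like minimal surfaces at the critical regularity: global well-posedness in dimensions $n\ge 4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the time-like minimal surface equation in $n\ge4$ space dimensions, in any codimension, is globally well-posed for data that are small in the scale-invariant Besov space, and that the solutions scatter. As a consequence, it is locally well-posed for large data in $H^s$ for every $s$ above the scaling exponent. The best previous result required $1/6$ of a derivative more. The proof combines a parametrization obtained by flowing the surface normally through frequency scales with a lossless interaction Morawetz inequality for waves on rough metrics.

## 1. Introduction

Let $\mathring g$ be the Minkowski metric and $\partial=(\partial_t,\nabla_x)$. The graph of $u:\mathbb R^{1+n}\to\mathbb R^d$ is a time-like minimal surface in Minkowski space $\mathbb R^{1+n+d}$ when the metric $g$ below is Lorentzian and

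$$
g^{\alpha\beta}\partial_\alpha\partial_\beta u=0,\qquad g_{\alpha\beta}=\mathring g_{\alpha\beta}+\partial_\alpha u\cdot\partial_\beta u. \tag{1.1}
$$

The scaling exponent for data $u[0]=(u,u_t)(0)\in H^s\times H^{s-1}$ is $s_c=\frac n2+1$. For $n\geq 3$, local well-posedness was known in the following ranges.

| Range | Source |
|---|---|
| $s>s_c+1$ | Hughes–Kato–Marsden [HKM] |
| $s>s_c+\frac12$ | Smith–Tataru [ST], for general quasilinear equations and $n\le5$; sharp in that class for $n=3$ by Lindblad [L1] |
| $s>s_c+\frac14$ | Ai–Ifrim–Tataru [AIT], for $d=1$ |
| $s>s_c+\frac16$ | Moschidis–Rodnianski [MR], for $n=3$ and all $d$; they note that the same holds for $n\ge4$ |

Global existence for small, smooth, localized data is due to Brendle [B] and Lindblad [L2]. Wang–Zhou [WZ] reached the critical regularity for radial solutions with $n=3$. Critical results have recently been obtained for other quasilinear dispersive flows, namely water waves [IPT] and the skew mean curvature flow [SZZ]. For quasilinear wave equations, [AIT] remarks that "getting to $s_c$ has so far proved impossible in any problem of this type."

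We reach $s_c$, with no symmetry assumption. Let $\dot B=\dot B^{n/2}_{2,1}(\mathbb R^n)$, with norm $\sum_{\nu\in2^{\mathbb Z}}\nu^{n/2}\|P_\nu f\|_{L^2}$. The norm $\|\partial u(0)\|_{\dot B}$ is scale invariant.

**Theorem 1.** *Let $n\ge4$ and $d\ge1$. There is $\epsilon>0$ such that every $u[0]\in\dot H^1\times L^2$ with $\|\partial u(0)\|_{\dot B}<\epsilon$ generates a global solution of (1.1) with the following properties.*

1. *$\sup_t\|\partial u(t)\|_{\dot B}\lesssim\|\partial u(0)\|_{\dot B}$.*
2. *Any two such solutions satisfy $\sup_t\|\partial(u-u')(t)\|_{L^2}\lesssim\|\partial(u-u')(0)\|_{L^2}$.*
3. *The map $\partial u(0)\mapsto\partial u$ is continuous from $\mathcal X$ to $C_b(\mathbb R;\mathcal X)$, for $\mathcal X=L^2\cap\dot B$ and for $\mathcal X=H^\sigma$ with $\frac n2<\sigma<4n$. If $\partial u(0)\in H^\infty$, then $u$ is the classical smooth solution.*
4. *There are free waves $u_\pm$ with $\|\partial(u-u_\pm)(t)\|_{L^2\cap\dot B}\to0$ as $t\to\pm\infty$.*

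The energy norm of the data may be arbitrarily large, and the constants depend only on $n$ and $d$. As in [AIT], rough solutions are unique as limits of smooth solutions. They solve the divergence form of (1.1) in distributions.

**Corollary 2.** *Let $n\ge4$ and $s>s_c$. Every time-like datum in $H^s\times H^{s-1}$, of any size, has a neighborhood and a time $T>0$ with the following property. Smooth solutions with data in this neighborhood exist on $[-T,T]$, and the solution map extends continuously to the whole neighborhood, with values in $C([-T,T];H^s\times H^{s-1})$.*

This range is optimal, since for $s\le s_c$ every neighborhood contains data that are not time-like. We obtain no improvement for $n=2,3$.

**The method.** Following [AIT, §11], let $u_\lambda$ solve (1.1) with data truncated at frequency $\lambda$, so that $\lambda\partial_\lambda u_\lambda$ solves the linearized equation. We parametrize these surfaces so that they move normally as $\lambda$ increases. The connection coefficients then become sums of products of two waves, with balanced derivatives. Moschidis–Rodnianski [MR] first found a gauge with this property, by solving an elliptic-parabolic system. Ours comes from an ODE, in the spirit of Tao's frequency-by-frequency gauge [T] and Toro's parametrizations [To].

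Earlier work estimates these products by Strichartz estimates, which lose derivatives on rough metrics. We instead integrate them against energy densities, which requires only bilinear $L^2$ estimates. Ifrim–Tataru [IT] used this strategy for Schrödinger flows, building on the interaction Morawetz identities of [CKSTT, PV]. Our main analytic result, Proposition 4, is a lossless estimate of this kind for wave equations. It uses no parametrix and no control of caustics.

**Conventions.** Convolutions and Fourier multipliers act in $x$ only, and $\iint$ denotes integration over $\mathbb R^{1+n}$. Put

$$
\chi_\nu(x)=\nu^n\langle\nu x\rangle^{-2n},\qquad \kappa_\nu(x)=\nu^3\langle\nu x\rangle^{-7/2},\qquad \chi=\chi_1,\quad\kappa=\kappa_1 .
$$

Since $n>7/2$, for $\nu\le\mu$ we have

$$
\chi_\mu*\chi_\nu\lesssim\chi_\nu\le\mu^{n-3}\kappa_\mu,\qquad \kappa_\mu*\chi_\nu\lesssim(\nu/\mu)^{1/2}\kappa_\nu,\qquad \kappa_\nu\le(\mu/\nu)^{1/2}\kappa_\mu. \tag{1.2}
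$$

Let $2^*=\frac{2n}{n-2}$. A smooth function $f$ on $\mathbb R^{1+n}$ is *tame* if

$$
f\in L^\infty_tL^{2^*}_x,\qquad \partial^{j+1}f\in L^\infty_tL^2_x,\qquad \partial^jf\in L^2_tL^\infty_x\qquad(j\ge0).
$$

By Sobolev embedding in $t$, these conditions can be expressed through norms on unit time slabs. They are therefore invariant under diffeomorphisms that move points a bounded distance and have, together with their inverses, bounded derivatives. Tameness is used only qualitatively.

## 2. A positivity lemma

For a constant metric $\mathsf g$ close to $\mathring g$, write

$$
\mathsf g^{\alpha\beta}\partial_\alpha\partial_\beta=|\mathsf g^{00}|\big(-(\partial_t+\mathbf s\cdot\nabla_x)^2+|A\nabla_x|^2\big),
$$

where $A$ is symmetric and close to the identity. Set

$$
H_\pm(\xi)=\mathbf s\cdot\xi\pm|A\xi|,\qquad \mathbf v_{\mathsf g}(\xi,\eta)=\mathbf s+\frac{A^2(\xi+\eta)}{|A\xi|+|A\eta|}.
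$$

Then $H_+(\xi)-H_+(\eta)=\mathbf v_{\mathsf g}\cdot(\xi-\eta)$.

Let $w\in L^2(\mathbb R^n)$ have Fourier support in $\frac13\le|\xi|\le3$. For a smooth symbol $b(\xi,\eta)$ and a kernel $Q(z,\xi,\eta)$, define

$$
\{b\}(x)=(2\pi)^{-2n}\int e^{ix\cdot(\xi-\eta)}b(\xi,\eta)\,\hat w(\xi)\overline{\hat w(\eta)}\,d\xi\, d\eta,\qquad [Q](y)=\int\{Q(y-x,\cdot,\cdot)\}(x)\,dx .
$$

These are real when the symbol is real and symmetric in $\xi,\eta$. Cutting $b$ off outside a fixed annulus and taking its inverse Fourier transform gives

$$
|\{b\}|\lesssim\|b\|_{C^{4n}}(\chi*|w|)^2. \tag{2.1}
$$

The same bound holds with two different inputs. On kernels, define the operators

$$
\mathcal D_0=-\mathbf v_{\mathsf g}\cdot\nabla_z,\qquad\mathcal D_i=\partial_{z_i},\qquad\mathcal L=\mathsf g^{\alpha\beta}\mathcal D_\alpha\mathcal D_\beta .
$$

For a free half-wave $w$ one has $\partial_\alpha[Q]=[\mathcal D_\alpha Q]$. In that case the next lemma says that $a_{\mathsf g}*|w|^2$ is convex in space-time and that $\Box_{\mathsf g}^2$ of it is negative.

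**Lemma 3.** *Let $n\ge4$. There is a smooth real function $a$, with $|\nabla^pa(z)|\lesssim_p\langle z\rangle^{1-p}$ for $p\ge1$, such that $a_{\mathsf g}(z)=a(A^{-1}z)$ satisfies*

$$
[\mathcal D_\alpha\mathcal D_\beta a_{\mathsf g}]V^\alpha V^\beta\gtrsim|V|^2\,\kappa*|w|^2\quad(V\in\mathbb R^{1+n}),\qquad -[\mathcal L^2a_{\mathsf g}]\gtrsim\kappa*|w|^2 .
$$

*Proof.* After translating and substituting $x=Ax'$, we may assume that $y=0$ and $\mathsf g=\mathring g$, with a slightly larger annulus. This replaces $V=(V^0,V')$ by $(V^0,A^{-1}(V'-V^0\mathbf s))$.

*The weight.* Let

$$
\rho=(\tau^2+|z|^2)^{1/2},\qquad a_0(z)=\int_1^\infty(\rho-\tau)\,\tau^{-3/2}d\tau .
$$

For a unit vector $\omega$, put $\Delta_\omega=\Delta-(\omega\cdot\nabla)^2$ and $\sigma^2=\tau^2+(z\cdot\omega)^2$. We have $\Delta_\omega\rho^p=p(p+n-3)\rho^{p-2}-p(p-2)\sigma^2\rho^{p-4}$, and hence

$$
-\Delta_\omega^2\rho=\frac{(n-2)(n-4)}{\rho^3}+\frac{6(n-4)\sigma^2}{\rho^5}+\frac{15\sigma^4}{\rho^7}.
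$$

All three terms are nonnegative because $n\ge4$. Also $\nabla^2\rho\ge\tau^2\rho^{-3}I$.

Take $a(z)=Ra_0(z/R)$ with $R$ large, and put $\varrho=\langle z/R\rangle$. Until the end of the proof, constants are independent of $R$. Say that $Q$ has *order $-p$* if $|\nabla_z^q\partial_{\xi,\eta}^\gamma Q|\lesssim(R\varrho)^{-p-q}$ for all $q,\gamma$. Thus $\nabla^{p+1}a$ has order $-p$. Integrating in $\tau$, and using the range $\tau\ge\varrho$ for the lower bounds, we get

$$
\nabla^2a\gtrsim R^{-1}\varrho^{-3/2}I,\qquad -\Delta_\omega^2a=\sum_{l=0}^2p_l(z)(z\cdot\omega)^{2l},\qquad p_0\gtrsim R^{-3}\varrho^{-7/2}. \tag{2.2}
$$

Here each $p_l$ is nonnegative and has order $-3-2l$.

*Three rules.* Put $N^2=R^{-3}\int\varrho^{-7/2}|w|^2$. Convolution with $\chi$ is bounded on $L^2(\varrho^{-p}dx)$ for $0\le p\le5$, and so are smooth compactly supported multipliers.

(i) If $Q$ has order $-p$ with $p=4$ or $5$, then $|[Q]|\lesssim R^{3-p}N^2$. This follows from (2.1).

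(ii) We have $[i(\xi-\eta)Q]=[\nabla_zQ]$, by integration by parts. If $Q$ has order $-3$ and vanishes for $\xi=\eta$, then Taylor's formula and (i) give $|[Q]|\lesssim R^{-1}N^2$.

(iii) Write $\omega_\xi=\xi/|\xi|$. Suppose $Q$ is real, symmetric and of order $-3$, and that $Q(z,\xi,\xi)=-r(\xi)^2\Delta_{\omega_\xi}^2a$ for a fixed smooth $r>0$. Then $[Q]\gtrsim N^2$ for large $R$.

To prove (iii), use (ii) to replace $Q$ by $r(\xi)r(\eta)\sum_l p_l\,(z\cdot\omega_\xi)^l(z\cdot\omega_\eta)^l$. The bracket of each summand is the integral of $p_l$ against a square. The term $l=0$ is $\int p_0|r(D)w|^2\gtrsim N^2$.

*The second inequality.* Here $\mathcal L=\Delta-(\mathbf v\cdot\nabla)^2$ and $\mathbf v(\xi,\xi)=\omega_\xi$, so (iii) applies with $r=1$.

*The first inequality.* Let $|V|=1$, and put

$$
\theta_\xi=V'-V^0\omega_\xi,\qquad e=\frac{\omega_\xi+\omega_\eta}2-\mathbf v=\frac{(|\eta|-|\xi|)(\omega_\xi-\omega_\eta)}{2(|\xi|+|\eta|)} .
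$$

Writing $a''$ for the Hessian form, the kernel $a''(V'-V^0\mathbf v,V'-V^0\mathbf v)$ equals

$$
a''(\theta_\xi,\theta_\eta)+\tfrac14(V^0)^2a''(\omega_\xi-\omega_\eta,\omega_\xi-\omega_\eta)+V^0a''(\theta_\xi+\theta_\eta,e)+(V^0)^2a''(e,e).
$$

We treat the four terms in order.

- By (2.2), the first contributes at least $cN_1^2$, where $N_1^2=R^{-1}\int\varrho^{-3/2}|\theta(D)w|^2$.
- In the second, write $\omega_\xi-\omega_\eta=L(\xi,\eta)(\xi-\eta)$, with $L(\xi,\eta)=L(\eta,\xi)$ and $L(\xi,\xi)=|\xi|^{-1}(I-\omega_\xi\otimes\omega_\xi)$. Two integrations by parts give a kernel of order $-3$ with diagonal value $-\frac14(V^0)^2|\xi|^{-2}\Delta^2_{\omega_\xi}a$. By (iii), it contributes at least $c(V^0)^2N^2$.
- The symbol $e$ vanishes to second order on the diagonal. Two integrations by parts bound the third contribution by $CR^{-3}\|\varrho^{-3/4}\theta(D)w\|_2\|\varrho^{-9/4}w\|_2\lesssim R^{-1}N_1N$.
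- Four integrations by parts bound the last contribution by $CR^{-2}N^2$.

If $|V^0|\le\frac12$, then $|\theta_\xi|\ge\frac13$, and so $N\lesssim N_1$. Thus in all cases $N_1^2+(V^0)^2N^2\gtrsim N_1^2+N^2$. Fixing $R$ large finishes the proof. ∎

## 3. An interaction Morawetz inequality on rough metrics

Let $g$ be a smooth metric on $\mathbb R^{1+n}$ with bounded derivatives and $|g-\mathring g|\le\epsilon_1$, where $\epsilon_1=\epsilon_1(n)$ is small. Let $W\ge0$. Call $(g,W)$ *admissible* if

$$
|\partial g|\lesssim W,\qquad |g(t,x)-g(t,y)|\lesssim|x-y|\,\big(W(t,x)+W(t,y)\big). \tag{3.1}
$$

For a tame real function $\phi$, possibly vector valued, let $\mathcal H(\phi)$ consist of the functions

$$
|\partial\phi|,\qquad(\chi_\nu*|\partial\phi|^2)^{1/2}\quad(\nu>0),\qquad\frac{|\phi(t,x)|}{|x-\gamma(t)|}\quad(\gamma:\mathbb R\to\mathbb R^n\text{ measurable}).
$$

Put $F_\phi=g^{\alpha\beta}\partial_\alpha\partial_\beta\phi$ and

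$$
\|\phi\|_{g,W}^2=\|\partial\phi\|_{L^\infty L^2}^2+\sup_{h\in\mathcal H(\phi)}\iint\big(Wh^2+|F_\phi|h\big).
$$

The weight $W$ enters only through these integrals. We assume no bound on $\|W\|_{L^1L^\infty}$.

**Proposition 4.** *Let $n\ge4$. Let $(g,W)$ and $(\tilde g,\tilde W)$ be admissible, and suppose that for some $\mu>0$*

$$
|g(t,x)-\tilde g(t,y)|\lesssim(\mu^{-1}+|x-y|)\big(W(t,x)+\tilde W(t,y)\big). \tag{3.2}
$$

*Then all tame $\phi,\psi$ satisfy*

$$
\iint\Big(\kappa_\mu*\big(|\phi|^2+\mu^{-2}|\partial\phi|^2\big)\Big)|\partial\psi|^2+\big(\kappa_\mu*|\partial\phi|^2\big)|\psi|^2
\lesssim\big(\|\phi\|_{g,W}^2+\|\mu^{-2}\Delta\phi\|_{g,W}^2\big)\|\psi\|_{\tilde g,\tilde W}^2 .
$$

*Proof.* We may take $\phi,\psi$ scalar. Let $P$ be a smooth real radial multiplier supported in $\frac12\le|\xi|\le2$, and put $\varphi=P(D/\nu)\phi$. We first prove

$$
\iint\Big(\kappa_\nu*\big(\varphi^2+\nu^{-2}|\partial\varphi|^2\big)\Big)\big(|\partial\psi|^2+\nu^2\psi^2\big)\lesssim\Lambda\,\|\phi\|^2_{g,W}\|\psi\|^2_{\tilde g,\tilde W},\qquad\Lambda=1+\frac\nu\mu. \tag{3.3}
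$$

By scaling, assume $\nu=1$.

**Step 1: reduction to a half-wave.** Set

$$
h=(\chi*|\partial\phi|^2)^{1/2},\qquad\mathcal E=Wh+\chi*\big(|F_\phi|+W|\partial\phi|+Wh\big).
$$

Then $|\varphi|+|\partial\varphi|+\chi*h\lesssim h$ and $\chi*\mathcal E\lesssim\mathcal E$. Consequently

$$
\iint h\,\mathcal E\lesssim\|\phi\|_{g,W}^2. \tag{3.4}
$$

If $S$ decreases rapidly, then (3.1) gives, at each time,

$$
\int|S(x-x')|\,|g(x)-g(x')|\,(|\partial\phi|+h)(x')\,dx'\lesssim\mathcal E(x). \tag{3.5}
$$

Thus, in compositions of operators $b(g(t,x),D)$ with smooth compactly supported symbols, we may freeze all coefficients at the output point with error $O(\mathcal E)$. Derivatives falling on coefficients also give $O(\mathcal E)$.

Write the equation for $\phi$ as $\phi_{tt}=\partial_i(c^{i\alpha}(g)\partial_\alpha\phi)+O(|F_\phi|+W|\partial\phi|)$. Applying $P$ and freezing coefficients gives

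$$
\varphi_{tt}+i(H_++H_-)(g,D)\varphi_t-(H_+H_-)(g,D)\varphi=O(\mathcal E).
$$

Let $\tilde P$ equal $1$ on the support of $P$ and be supported in $\frac13\le|\xi|\le3$. Define $w=\varphi_t+i\tilde PH_-(g,D)\varphi$. Then $|w|\lesssim h$ and

$$
w_t+iH_+(g,D)w=O(\mathcal E). \tag{3.6}
$$

Moreover $w=\varphi_t-i|D|\varphi+O(\epsilon_1\,\chi*|\varphi|)$. Since $\varphi$ is real and $\epsilon_1$ is small,

$$
\kappa*(\varphi^2+|\partial\varphi|^2)\lesssim\kappa*|w|^2. \tag{3.7}
$$

**Step 2: conservation laws.** Form the densities $\{b\}$ from $w(t)$. By (2.1), (3.5) and (3.6),

$$
\partial_t\{b\}=-\{i(H_+(\xi)-H_+(\eta))b\}+O(h\mathcal E)=-\operatorname{div}_x\{\mathbf v_{g(t,x)}b\}+O(h\mathcal E).
$$

Here $H_+$ is evaluated at $g(t,x)$, and the errors are proportional to a fixed $C^k$ norm of $b$.

Now let $Q(\mathsf g,z,\xi,\eta)$ be a kernel of order $-p$ that depends smoothly on $\mathsf g$. In $[Q](t,y)$ we always take $\mathsf g=\tilde g(t,y)$. We claim that

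$$
\big|\partial_\alpha[Q]-[\mathcal D_\alpha Q]\big|(t,y)\lesssim\Lambda\int\langle x-y\rangle^{-p}\Big((h\mathcal E)(t,x)+\tilde W(t,y)\,h(t,x)^2\Big)dx. \tag{3.8}
$$

Derivatives of $\tilde g(t,y)$ produce the last term, and for $\alpha\ne0$ there is no other error. For $\alpha=0$, insert the conservation law and integrate by parts in $x$. This gives the kernel $-\mathbf v_{g(t,x)}\cdot\nabla_zQ$. Replacing $g(t,x)$ by $\tilde g(t,y)$ in it costs

$$
\int\langle x-y\rangle^{-p-1}|g(t,x)-\tilde g(t,y)|\,h(t,x)^2dx .
$$

By (3.2), this is bounded by the right side of (3.8).

**Step 3: the multiplier.** With $a$ from Lemma 3, define

$$
X_\alpha=[\mathcal D_\alpha a_{\mathsf g}],\qquad q=[\mathcal La_{\mathsf g}],\qquad q_\alpha=[\mathcal D_\alpha\mathcal La_{\mathsf g}].
$$

These kernels have orders $0$, $-1$ and $-2$. Raising indices with $\tilde g$, set

$$
J^\alpha=\partial^\alpha\psi\,X^\beta\partial_\beta\psi-\tfrac12X^\alpha\,\partial^\beta\psi\,\partial_\beta\psi+\tfrac12q\,\psi\,\partial^\alpha\psi-\tfrac14q^\alpha\psi^2 .
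$$

By (3.8) and the identity $\tilde g^{\alpha\beta}[\mathcal D_\alpha\mathcal D_\beta a_{\mathsf g}]=q$,

$$
\partial_\alpha J^\alpha=[\mathcal D_\alpha\mathcal D_\beta a_{\mathsf g}]\,\partial^\alpha\psi\,\partial^\beta\psi-\tfrac14[\mathcal L^2a_{\mathsf g}]\,\psi^2+\mathrm{Err}. \tag{3.9}
$$

Put $\tilde F=\tilde g^{\alpha\beta}\partial_\alpha\partial_\beta\psi$ and $\tilde h_x(y)=|\partial\psi(y)|+\langle x-y\rangle^{-1}|\psi(y)|$. Then

$$
|\mathrm{Err}(y)|\lesssim\Lambda\int\Big((h\mathcal E)(x)\,\tilde h_x(y)^2+h(x)^2\big(\tilde W\tilde h_x^2+|\tilde F|\tilde h_x\big)(y)\Big)dx .
$$

Hardy's inequality gives $\sup_x\|\tilde h_x\|_{L^2_y}\lesssim\|\partial\psi(t)\|_{L^2}$. Therefore

$$
\iint|\mathrm{Err}|\lesssim\Lambda\|\partial\psi\|_{L^\infty L^2}^2\iint h\mathcal E+\Lambda\|h\|_{L^\infty L^2}^2\int\sup_x\int\big(\tilde W\tilde h_x^2+|\tilde F|\tilde h_x\big)\,dy\,dt .
$$

Use (3.4) in the first term. In the second, choose a measurable near-maximizer $x=\gamma(t)$. Both terms are then bounded by the right side of (3.3), and so is $\sup_t\|J(t)\|_{L^1}$, again by Hardy's inequality. Integrating (3.9) and applying Lemma 3 and (3.7) proves (3.3).

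**Step 4: summation.** For $\nu\le\mu$, use $|\varphi|^2\lesssim\chi_\nu*|\varphi|^2$, the same bound for $\partial\varphi$, and the second inequality in (1.2). By (3.3), $P_\nu\phi$ satisfies the desired estimate with an extra factor $(\nu/\mu)^{1/2}$.

For $\nu>\mu$, write $P_\nu\phi=(\mu/\nu)^2P'(D/\nu)(\mu^{-2}\Delta\phi)$ and apply (3.3) to $\mu^{-2}\Delta\phi$. This gains $(\mu/\nu)^4$. We lose $\nu/\mu$ from $\Lambda$, $(\nu/\mu)^{1/2}$ from (1.2), and $(\nu/\mu)^2$ from the weight on $\partial\phi$. The net factor is $(\mu/\nu)^{1/2}$. Summing square roots over dyadic $\nu$ completes the proof. ∎

## 4. Qualitative theory

Call Schwartz data *regular* if the classical solution of (1.1) is global and tame, with $\|\partial u\|_{L^\infty}<\frac1{10}$.

**Lemma 5.**

(a) *Along a smooth curve of Schwartz data, the regular parameters form an open set. On this set the solution depends smoothly on the parameter. The solution and its parameter derivative are tame, locally uniformly.*

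(b) *Schwartz data are regular if the solution is global, $\|\partial u\|_{L^\infty}<\frac1{10}$, and $\partial u\in L^\infty H^{4n}\cap L^4_{t,x}$.*

*Proof.* We use the classical local theory [HKM] and the flat Strichartz estimate [KT]

$$
\|f\|_{L^2L^8}\lesssim\|\partial f(T)\|_{\dot H^{\gamma-1}}+\|\Box f\|_{L^1\dot H^{\gamma-1}},\qquad\gamma=\tfrac{3n-4}8\ge1 .
$$

After eliminating $u_{tt}$ from the nonlinearity, (1.1) reads $\Box u=G(\partial u)\nabla_x\partial u$, where $G$ vanishes to second order at $0$.

On an interval $I=[T,T']$, let $S=\|\partial u\|_{L^2(I;W^{n+1,8})}$ and $E=\|\partial u\|_{L^\infty(I;H^{4n})}$. Let $S_T$ be the norm $S$ on $[T,\infty)$ of the free wave with data $u[T]$. Since $W^{n+1,8}\subset W^{1,\infty}$, the classical energy estimate gives

$$
\|\partial u\|_{L^\infty(I;H^j)}\lesssim_j e^{C_jS^2}\|\partial u(T)\|_{H^j}. \tag{4.1}
$$

Estimate $\Box u$ in $L^1H^{2n+1}$, placing the factor with the most derivatives in $L^4$ and two other factors in $L^8$. This gives

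$$
S\le S_T+C(E)\,S^2\,\|\partial u\|_{L^\infty(I;W^{2n+2,4})}. \tag{4.2}
$$

If $S$ is finite on all of $\mathbb R$, then (4.1) and the Strichartz estimate show that $u$ is tame. The coefficients of the linearized equation then differ from the flat ones by functions in $L^1W^{j,\infty}$, for every $j$. The same two estimates show that its solutions with Schwartz data are tame.

For (b), uniform continuity in time gives $\|\partial u(t)\|_{L^4}\to0$ as $t\to\infty$. By interpolation, the last factor in (4.2) tends to zero as $T\to\infty$. Since $S_T\lesssim E$, continuity in $T'$ gives $S<\infty$. Negative times are treated in the same way.

For (a), note that a tame solution has $S_T\to0$ and $\|\partial u(T)\|_{L^\infty}\to0$. Fix $T$ large. Nearby solutions exist on $[-T,T]$, and at time $T$ they satisfy the same smallness conditions and a fixed $H^{4n}$ bound. Now (4.1), (4.2) and the inequality $\|\partial u(t)\|_{L^\infty}^2\le\|\partial u(T)\|^2_{L^\infty}+CS^2$ close a bootstrap with $S\le2S_T$. ∎

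## 5. The a priori estimate

Let $\mathcal S_0$ be the class of Schwartz data with compact Fourier support away from the origin. Fix $u[0]\in\mathcal S_0$ with $\|\partial u(0)\|_{\dot B}<\epsilon$.

Let $\zeta$ be a radial bump function equal to $1$ near $0$, and let $u_\lambda$ solve (1.1) with data $\zeta(D/\lambda)u[0]$. There is $\lambda_0>0$ such that $u_\lambda=0$ for $\lambda\le\lambda_0$. A dot denotes $\lambda\partial_\lambda$, and $\int^\lambda f_\mu$ means $\int_{\lambda_0}^\lambda f_\mu\,d\mu/\mu$. Put

$$
v_\lambda=\dot u_\lambda,\qquad c_\lambda=\lambda^{n/2}\|\partial v_\lambda(0)\|_{L^2},\qquad\text{so that}\quad\int^\infty c_\mu\lesssim\epsilon .
$$

**Proposition 6.** *Let $\epsilon$ be small, and suppose that the data of $u_\mu$ are regular for all $\mu\le\lambda$. Then*

$$
\|\partial^{j+1}v_\lambda\|_{L^\infty L^2}\lesssim\lambda^{j-n/2}c_\lambda\qquad(0\le j\le5n), \tag{5.1}
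$$

$$
\|\partial u_\lambda\|_{L^\infty}\lesssim\epsilon,\qquad\|\partial u_\lambda\|_{L^4_{t,x}}\lesssim\int^\lambda\mu^{-(n+1)/4}c_\mu . \tag{5.2}
$$

*Moreover, every tame solution $v$ of the equation linearized at $u_\lambda$ satisfies*

$$
\|\partial v\|_{L^\infty L^2}\lesssim\|\partial v(0)\|_{L^2}. \tag{5.3}
$$

The proof occupies this section. We often omit the subscript $\lambda$. We choose a small constant $\delta$ first, and then $\epsilon\ll\delta$.

### 5.1. The normal parametrization

Define diffeomorphisms $X_\lambda$ of $\mathbb R^{1+n}$ by

$$
\dot X^\alpha=-\big(g^{\alpha\beta}(\partial u)\,\partial_\beta u\cdot v\big)\circ X,\qquad X_{\lambda_0}=\mathrm{id}.
$$

Then $Y=(X,u\circ X)$ parametrizes the graph of $u_\lambda$, and its velocity $\psi:=\dot Y=(0,v)^\perp$ is normal.

From now on $(t,x)$ and $\partial$ refer to the common parameter space of the maps $Y_\lambda$. Derivatives in graph coordinates are written $\partial_X$. Let $g$ be the induced metric and $k$ the second fundamental form. Let $\nabla$ be the connection on normal-valued tensors, and put $\Box_g=\nabla^\alpha\nabla_\alpha$.

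Transport a constant orthonormal normal frame from $\lambda_0$ by $\dot N_a=-\langle\nabla^\alpha\psi,N_a\rangle\partial_\alpha Y$. We identify tensors with their components in the frame $(\partial_\alpha Y,N_a)$, and $|\cdot|$ is the Euclidean norm of these components. Let $\Gamma^\perp$ denote the normal connection coefficients, and let $\Gamma$ denote these together with the Christoffel symbols.

The ODEs above have tame coefficients. Hence $X-\mathrm{id}$, $g-\mathring g$, $\Gamma$, $k$ and $\psi$ are tame, locally uniformly in $\lambda$.

Write $\star$ for linear combinations of contractions. The standard formulas for a normal variation are

$$
\begin{gathered}
\partial_\alpha\dot Y=\nabla_\alpha\psi-\langle k_\alpha{}^\beta,\psi\rangle\partial_\beta Y,\qquad\dot g=-2\langle k,\psi\rangle,\qquad\dot k=\nabla^2\psi+k\star k\star\psi,\\
\dot\Gamma=\nabla k\star\psi+k\star\nabla\psi,\qquad\dot\Gamma^\perp=k\star\nabla\psi .
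\end{gathered} \tag{5.4}
$$

Minimality gives the Jacobi equation $\Box_g\psi=k\star k\star\psi$ and Simons' identity $\Box_gk=k\star k\star k$. By the Gauss and Ricci equations, the curvature of $\nabla$ has the form $k\star k$. Commuting derivatives, we obtain

$$
(\nabla^jk)^{\textstyle\cdot}=\nabla^{j+2}\psi+\mathcal C_j(\psi),\qquad\Box_g\nabla^j\psi=\mathcal C_j(\psi),\qquad\Box_g\nabla^jk=\mathcal C_j(k), \tag{5.5}
$$

where $\mathcal C_j(T)$ stands for any expression $\sum_{j_1+j_2+j_3=j}\nabla^{j_1}k\star\nabla^{j_2}k\star\nabla^{j_3}T$.

### 5.2. Pointwise geometry

Collect components into three vectors:

$$
\begin{aligned}
Z_\lambda&=\big(\lambda^{-i-j}\partial^i\nabla^j\psi\big)_{i\le n,\ j\le10n},\\
\Phi_\lambda&=\big(\lambda^{-i-j}\partial^i\nabla^j\psi\big)_{i\le n+2,\ i+j\le12n},\\
\Theta_\lambda&=\big(\lambda^{-j-2}\nabla^jk\big)_{n\le j\le12n}.
\end{aligned}
$$

The vector $\Theta$ is needed because the ODE for $k$ loses derivatives. Define

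$$
m_\lambda=\chi_\lambda*|\partial Z_\lambda|,\qquad M_\lambda=m_\lambda+\lambda\,\chi_\lambda*|Z_\lambda|,\qquad\vartheta_\lambda=\|M_\lambda\|_{L^\infty},
$$

$$
K^{(j)}_\lambda=\int^\lambda\mu^{j+1}m_\mu,\qquad K_\lambda=K_\lambda^{(0)},\qquad W_\lambda=\int^\lambda M_\mu K_\mu .
$$

The functions $m,M,K$ vary by at most a constant factor on spatial balls of radius $1/\lambda$, and $|\nabla_xM|\lesssim\lambda m$. The embedding $W^{n,1}\subset L^\infty$ on such balls gives

$$
|\psi|\lesssim\lambda^{-1}M,\qquad|\partial\nabla^j\psi|\lesssim\lambda^jm\quad(j\le10n). \tag{5.6}
$$

**Lemma 7.** *Suppose $\int^\lambda\vartheta_\mu\lesssim\delta$. Then:*

(a) $|\partial Y-\partial Y_{\lambda_0}|+|N-N_{\lambda_0}|\lesssim\int^\lambda m_\mu\lesssim\delta$.

(b) *$|\nabla^jk|\lesssim K^{(j)}$ for $j<10n$.*

(c) *$|\partial^i\Gamma|\lesssim\lambda^iW$ and $|\partial^{i+1}\Gamma^\perp|\lesssim\lambda^iK^2$ for $i\le n+3$.*

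(d) *For $\mu\le\lambda$, the pairs $(g_\mu,W_\mu)$ and $(g_\lambda,W_\lambda)$ are admissible and satisfy (3.2).*

*Proof.* The definitions and Hölder's inequality give

$$
\begin{gathered}
K\lesssim\delta\lambda,\qquad K^{(j)}\le\lambda^jK,\qquad W\lesssim\delta K,\qquad K^2\le2\lambda W,\\
K^{(i)}K^{(j)}\le KK^{(i+j)}\lesssim K^{(i+j+1)} .
\end{gathered} \tag{5.7}
$$

Fix a point and argue by continuity in $\lambda$. Assume that $|g-\mathring g|\le\epsilon_1$ and $y:=|\Gamma|+|k|+\lambda^{-1}|\nabla k|\le\lambda$. From $\nabla=\partial+\Gamma$ and (5.6),

$$
|\nabla^j\psi|\lesssim\lambda^{j-1}m+|\Gamma|^j|\psi|\lesssim\lambda^{j-1}M\qquad(1\le j\le10n+1). \tag{5.8}
$$

By (5.4) and (5.5), $\dot y\lesssim\lambda m+\vartheta y$. Gronwall's inequality gives $y\lesssim K\lesssim\delta\lambda$, and then $|\dot g|\lesssim\delta\vartheta$. This closes the continuity argument.

Part (a) follows from the ODEs for $\partial Y$ and $N$, since $|\nabla\psi|+|k||\psi|\lesssim m+\vartheta\int^\lambda m_\mu$.

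For (b), induction on $j$ with (5.5), (5.7) and (5.8) gives

$$
|(\nabla^jk)^{\textstyle\cdot}|\lesssim\lambda^{j+1}m+\vartheta\big(K^{(j)}+|\nabla^jk|\big),
$$

and Gronwall's inequality applies again.

For (c), the tensors $\dot\Gamma$ and $\dot\Gamma^\perp$ satisfy

$$
|\nabla^i\dot\Gamma|\lesssim\lambda^iMK,\qquad|\nabla^i\dot\Gamma^\perp|\lesssim\lambda^iK(m+K|\psi|)\lesssim\lambda^{i-1}(K\dot K+\vartheta K^2).
$$

Converting $\nabla^i$ into $\partial^i$ involves fewer than $i$ derivatives of $\Gamma$. So (c) follows by induction on $i$ and integration in $\lambda$.

For (d), we have $\mu|\dot g_\mu|+|\partial\dot g_\mu|\lesssim M_\mu K_\mu$. Treating $|x-x'|\le1/\mu$ and $|x-x'|>1/\mu$ separately, we obtain

$$
|\dot g_\mu(x)-\dot g_\mu(x')|\lesssim|x-x'|\big((M_\mu K_\mu)(x)+(M_\mu K_\mu)(x')\big).
$$

Integration in $\mu$ gives (3.1). Since also $|g_\lambda-g_\mu|\lesssim\mu^{-1}W_\lambda$, we get (3.2). ∎

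**Lemma 8.** *Under the same hypothesis, put $\Xi=\lambda^{-n-1}K^{(n)}$ and $G=|\partial\Theta|+\Xi$. Then*

$$
|F_\Theta|\lesssim WG,\qquad|F_\Phi|\lesssim W|\partial\Phi|+K^2|\Phi|+KMG .
$$

*Any solution $\psi'$ of the Jacobi equation on $Y_\lambda$ satisfies $|F_{\psi'}|\lesssim W|\partial\psi'|+K^2|\psi'|$.*

*Proof.* Iterating $\nabla=\partial+\Gamma$, and using Lemma 7(b) for $\nabla^nk$, gives

$$
\lambda|\Theta|\lesssim G,\qquad\lambda^{1-j}|\nabla^j\psi|\lesssim|\partial\Phi|+K|\psi|\quad(1\le j\le12n+1). \tag{5.9}
$$

The components of a tensor $T$ satisfy, schematically,

$$
F_T=\Box_gT+\Gamma\,\partial T+(\partial\Gamma+\Gamma\Gamma)T .
$$

When $T$ has no tangential index, the only derivative of a connection coefficient that occurs is $\partial\Gamma^\perp$. This proves the claim for $\psi'$. For $\Phi$, we differentiate this identity up to $n+2$ times. By Lemma 7(c), (5.7) and (5.9), all terms not involving $\Box_gT$ obey the stated bounds, for both $\Phi$ and $\Theta$.

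It remains to estimate the cubic terms in (5.5), for $j\le12n$.

In $\lambda^{-j}\mathcal C_j(\psi)$, order the indices so that $j_1\le j_2$. If $j_2<10n$, the term is $O(K^2|\Phi|)$. Otherwise $j_1,j_3\le2n$, and the term is $O(KM\lambda|\Theta|)$.

In $\lambda^{-j-2}\mathcal C_j(k)$ with $j\ge n$, order the indices so that $j_1\le j_2\le j_3$. Then $j_2\le6n$. If $j_3\ge n$, the term is $O(K^2|\Theta|)$. Otherwise (5.7) bounds it by $C\lambda^{-j-2}K^2K^{(j)}\le C\lambda^{-1}K^2\Xi$. In both cases it is $O(WG)$. ∎

### 5.3. Closing the estimates

Write $\|\cdot\|_\lambda=\|\cdot\|_{g_\lambda,W_\lambda}$ and

$$
b_\lambda=\lambda^{n/2}\|\Phi_\lambda\|_\lambda .
$$

The function $b_\lambda$ is measurable, being lower semicontinuous by Fatou's lemma. The Hölder and Sobolev inequalities give $\vartheta_\lambda\lesssim b_\lambda$. We shall prove that

$$
\int^\lambda b_\mu\le\delta\quad\Longrightarrow\quad b_\lambda\lesssim c_\lambda . \tag{5.10}
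$$

Whenever Lemma 8 applies, tameness gives $W\in L^1L^\infty$ and $F_\Phi,F_\Theta\in L^1L^2$. So $\|\Phi\|_\lambda$ and $\|\Theta\|_\lambda$ are finite, and locally bounded in $\lambda$. Since $\int^\lambda\vartheta_\mu$ is continuous, this remains true slightly beyond any $\lambda$ satisfying the hypothesis of (5.10). As $\epsilon\ll\delta$, (5.10) and a continuity argument therefore give $b_\lambda\lesssim c_\lambda$ throughout the regular range.

Assume now the hypothesis of (5.10).

**Bilinear bounds.** Let $\mu\le\lambda$ and let $\Psi$ be tame. The components of $Z_\mu$ and of $\mu^{-2}\Delta Z_\mu$ are sums of components of $\Phi_\mu$. Apply Proposition 4 to $Z_\mu$ on $g_\mu$ and $\Psi$ on $g_\lambda$. Together with Cauchy–Schwarz and the first inequality in (1.2), it gives

$$
\|M_\mu h\|_{L^2_{t,x}}+\mu\|m_\mu\Psi\|_{L^2_{t,x}}+\mu\big\|m_\mu(\chi_\nu*|\Psi|^2)^{1/2}\big\|_{L^2_{t,x}}\lesssim\mu^{-1/2}b_\mu\|\Psi\|_\lambda \tag{5.11}
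$$

for all $\nu>0$ and for the first two kinds of $h\in\mathcal H(\Psi)$. The third kind follows from Hardy's inequality applied to $M_\mu\Psi$, because $|\nabla_x(M_\mu\Psi)|\lesssim M_\mu|\partial\Psi|+\mu m_\mu|\Psi|$.

Say that a function $f\ge0$ has *size $\mathsf N$* if $\|M_\mu f\|_{L^2_{t,x}}\lesssim\mu^{-1/2}b_\mu\mathsf N$ for all $\mu\le\lambda$. Every $h\in\mathcal H(\Psi)$ thus has size $\|\Psi\|_\lambda$. If $f$ and $f'$ have sizes $\mathsf N$ and $\mathsf N'$, then

$$
\iint Wff'\lesssim\delta^2\mathsf N\mathsf N',\qquad\iint K^2|\Psi|f\lesssim\delta^2\|\Psi\|_\lambda\mathsf N,\qquad\iint KMff'\lesssim\delta b_\lambda\mathsf N\mathsf N' . \tag{5.12}
$$

Indeed, by the definition of $W$ and Cauchy–Schwarz, the first integral is at most

$$
\int_{\mu_1\le\mu_2\le\lambda}\mu_1\|M_{\mu_1}f\|_{L^2}\|M_{\mu_2}f'\|_{L^2}\frac{d\mu_1d\mu_2}{\mu_1\mu_2}\lesssim\mathsf N\mathsf N'\int_{\mu_1\le\mu_2\le\lambda}\Big(\frac{\mu_1}{\mu_2}\Big)^{1/2}b_{\mu_1}b_{\mu_2}\frac{d\mu_1d\mu_2}{\mu_1\mu_2}.
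$$

For the second, expand $K^2$ in the same way and pair the higher-frequency factor $\mu_2m_{\mu_2}$ with $\Psi$. The third is the first computation with $\mu_2=\lambda$ fixed.

Next, for all $\mu,\mu'\le\lambda$,

$$
\|M_\mu m_{\mu'}\|_{L^2_{t,x}}\lesssim\mu^{-1/2}b_\mu\,(\mu')^{-n/2}b_{\mu'} . \tag{5.13}
$$

If $\mu\le\mu'$, this is (5.11) at level $\mu'$ with $\Psi=\Phi_{\mu'}$. If $\mu'<\mu$, use $M_\mu^2\lesssim\chi_\mu*(|\partial\Phi_\mu|^2+\mu^2|\Phi_\mu|^2)$ and (5.11) at level $\mu$. This gives the bound $(\mu/\mu')(\mu')^{-1/2}\mu^{-n/2}b_\mu b_{\mu'}$, which is smaller than the right side of (5.13).

Since $\Xi=\int^\lambda(\mu/\lambda)^{n+1}m_\mu$, it follows that $G$ has size $\|\Theta\|_\lambda+\delta\lambda^{-n/2}$.

**Energy.** Call $S=\{t=f(x)\}$ a *slice* if $f$ is bounded and $|\nabla_xf|\le\frac12$. By Lemma 7(a), the sets $S_\tau=\{X_\lambda^0=\tau\}$ of constant graph time are slices. The energy identity with multiplier $\partial_t$ gives, for any two slices,

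$$
\|\partial\Psi\|^2_{L^2(S')}\lesssim\|\partial\Psi\|^2_{L^2(S)}+\iint\big(W|\partial\Psi|^2+|F_\Psi||\partial\Psi|\big).
$$

In particular $\|\partial\Psi\|_{L^2(S)}\lesssim\|\Psi\|_\lambda$ on every slice. If $\|\Psi\|_\lambda<\infty$, then (5.12) lets us absorb the terms containing $W$:

$$
\|\Psi\|_\lambda^2\lesssim\|\partial\Psi\|_{L^2(S_0)}^2+\sup_{h\in\mathcal H(\Psi)}\iint|F_\Psi|h . \tag{5.14}
$$

**Initial data.** Use graph coordinates and the normal frame $(0,e_a)^\perp$. In this frame the components of $\psi$ are $v$, and those of $k$ are $\partial_X^2u$. The connection coefficients are linear in $\partial_X^2u$, with coefficients that are smooth functions of $\partial_Xu$. By Lemma 7(a), tensor norms in the two frames are comparable.

On $S_0$, equation (1.1) and its linearization express all time derivatives through spatial derivatives of the data, which have frequency $\lesssim\lambda$. The data of $v$ have frequency $\approx\lambda$. The Bernstein and Gagliardo–Nirenberg inequalities give, on $S_0$,

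$$
\|\partial_X^{j+1}u\|_{L^\infty}\lesssim\epsilon\lambda^j,\qquad\|\partial_X^jv\|_{L^2}\lesssim\lambda^{j-1-n/2}c_\lambda\qquad(j\ge0),
$$

$$
\|\nabla^jk\|_{L^2}\lesssim\|\partial_Xu(0)\|_{\dot H^{j+1}}\lesssim\epsilon\lambda^{j+1-n/2}\qquad(j\ge n).
$$

With Lemma 7(c), these imply

$$
\|\partial\Theta\|_{L^2(S_0)}\lesssim\epsilon\lambda^{-n/2},\qquad\|\partial\Phi\|_{L^2(S_0)}\lesssim\lambda^{-n/2}c_\lambda .
$$

**Proof of (5.10).** Combine (5.14), Lemma 8 and (5.12). For $\Theta$ we get

$$
\|\Theta\|_\lambda^2\lesssim\epsilon^2\lambda^{-n}+\delta^2\big(\|\Theta\|_\lambda+\delta\lambda^{-n/2}\big)\|\Theta\|_\lambda .
$$

Hence $G$ has size $\delta\lambda^{-n/2}$. For $\Phi$ we then get

$$
\|\Phi\|_\lambda^2\lesssim\lambda^{-n}c_\lambda^2+\delta^2\|\Phi\|_\lambda^2+\delta b_\lambda\cdot\delta\lambda^{-n/2}\|\Phi\|_\lambda=\lambda^{-n}c_\lambda^2+2\delta^2\|\Phi\|_\lambda^2 .
$$

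For small $\delta$, this proves (5.10).

### 5.4. Return to the graph

Spatial translates of a slice are slices. So $\|m_\mu\|_{L^2(S)}\lesssim\mu^{-n/2}c_\mu$ on every slice $S$. Also $\|m_\mu\|_{L^\infty}\lesssim c_\mu$. Interpolation gives $\|m_\mu\|_{L^n(S)}\lesssim\mu^{-1}c_\mu$, and hence $\|K\|_{L^n(S)}\lesssim\epsilon$. By the Sobolev inequality on $S$,

$$
\|K\Psi\|_{L^2(S)}\lesssim\epsilon\|\partial\Psi\|_{L^2(S)} . \tag{5.15}
$$

Lemma 7(b) and induction give $|\partial_X^{j+2}u|\lesssim\lambda^jK$ for $j\le5n$. Using (5.9), we deduce

$$
|\partial_X^{j+1}v|\lesssim\lambda^j\big(|\partial\Phi|+K|\psi|\big).
$$

Taking $L^2$ norms on $S_\tau$ proves (5.1).

Lemma 7(a) gives $|\partial_Xu|\lesssim\int^\lambda m_\mu$, and (5.13) gives $\|m_\mu\|_{L^4_{t,x}}\lesssim\mu^{-(n+1)/4}c_\mu$. This proves (5.2).

Finally, let $v$ be any tame solution of the linearized equation. Then $\psi'=(0,v)^\perp$ solves the Jacobi equation. Lemma 8, (5.12) and (5.14) give $\|\psi'\|_\lambda\lesssim\|\partial\psi'\|_{L^2(S_0)}$. The connection coefficients in both frames are $O(K)$. So (5.15) shows that $\|\partial\psi'\|_{L^2(S_\tau)}\approx\|\partial_Xv(\tau)\|_{L^2}$. This proves (5.3) and completes the proof of Proposition 6. ∎

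## 6. Proofs of the main results

We now use graph coordinates again.

*Proof of Theorem 1.* First let $u[0]\in\mathcal S_0$. Suppose that the data of some $u_\lambda$ are not regular. By Lemma 5(a), there is a smallest such value $\lambda_*$. By (5.1), $\partial u_\lambda$ converges in $L^\infty H^{5n}$ as $\lambda\uparrow\lambda_*$. The limit gives the global classical solution $u_{\lambda_*}$, and it satisfies (5.2). By Lemma 5(b) its data are regular, a contradiction.

So all data in $\mathcal S_0$ with $\|\partial u(0)\|_{\dot B}<\epsilon$ are regular. Integrating (5.1) in $\lambda$ gives

$$
\sup_t\|P_\nu\partial u(t)\|_{L^2}\lesssim\sum_{\lambda\in2^{\mathbb Z}}\min(1,\lambda/\nu)^{4n}\,\|P_\lambda\partial u(0)\|_{L^2}. \tag{6.1}
$$

This set of data is convex. Join two of its elements by a segment and apply (5.3) to the derivative of the solution along the segment. This proves assertion 2 for data in $\mathcal S_0$.

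By density, the solution map extends uniquely to all data in the theorem, and assertion 2 and (6.1) persist. Assertion 1 follows from (6.1) by Schur's test.

Now suppose that a sequence of data converges in $\mathcal X$. By assertion 2, the gradients of the solutions converge in $L^\infty L^2$. By (6.1), their high-frequency tails are uniformly small in $L^\infty\mathcal X$. So they converge in $C_b(\mathbb R;\mathcal X)$, and in particular uniformly. We can therefore pass to the limit in $\partial_\alpha(\sqrt{|\det g|}\,g^{\alpha\beta}\partial_\beta u)=0$. For $H^\infty$ data, classical uniqueness and persistence of regularity identify $u$ with the smooth solution. This proves assertion 3.

Tame solutions have $\Box u\in L^1L^2$, so they scatter in the energy norm. By assertion 2, so do their limits. The bound (6.1) upgrades the convergence to $L^2\cap\dot B$. This proves assertion 4. ∎

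*Proof of Corollary 2.* We may assume $s<4n$, since larger $s$ are covered by [HKM].

We first note that Theorem 1 holds near any time-like plane $u=p\cdot(t,x)$, uniformly for $p$ in compact sets. Write $u=p\cdot(t,x)+\tilde u$. A linear change of variables that preserves the time foliation turns the induced metric of the plane into $\mathring g$. Section 5 then applies to $\tilde u$, with $\dot X$ defined as minus the tangential part of $(0,v)$. That section uses only that the vertical directions are transversal to the plane.

Orthogonality was used only in Lemma 5, to make the nonlinearity cubic. To recover that lemma, write the same surface as an orthogonal graph over the plane. The new variables are $X'=X+B\tilde u$ and $u'=C\tilde u$, where $B$ and $C$ are constant matrices and $C$ is invertible. The function $u'$ solves (1.1). Since $\tilde u$ is bounded with small gradient, this change of variables preserves tameness and the $L^4_{t,x}$ condition. It also preserves boundedness and closeness in Sobolev norms on time slabs. So the proof of Lemma 5, applied to $u'$ for large $|t|$, gives the lemma for $\tilde u$. The constant $\frac1{10}$ becomes a constant depending on $p$, and (5.1) supplies the one extra derivative needed for traces.

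Now localize as in [AIT, §11.1]. Given a time-like datum and a point $x_0$, let $p=\partial u(0,x_0)$. These slopes lie in a compact set of time-like slopes. Consider the data of

$$
r^{-1}\big(u(rt,x_0+rx)-u(0,x_0)\big)-p\cdot(t,x),
$$

multiplied by a fixed cutoff equal to $1$ on $|x|\le4$. Since $s>s_c$, their $H^s\times H^{s-1}$ norm tends to $0$ as $r\to0$, uniformly in $x_0$. The original datum, cut off to the exterior of a large ball, is also small.

We thus obtain finitely many small-data problems that cover $\mathbb R^n$. They remain small for all data in a neighborhood of the given one, and Theorem 1 solves each of them. Smooth solutions of (1.1) propagate with speed at most $1$, so these solutions agree on overlaps and patch together for $|t|\le r$. Assertion 3, with $\sigma=s-1$, gives the continuous extension. ∎

## References

[AIT] A. Ai, M. Ifrim, D. Tataru, *The time-like minimal surface equation in Minkowski space: low regularity solutions*, Invent. Math. 235 (2024), 745–891; arXiv:2110.15296.

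[B] S. Brendle, *Hypersurfaces in Minkowski space with vanishing mean curvature*, Comm. Pure Appl. Math. 55 (2002).

[CKSTT] J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Global existence and scattering for rough solutions of a nonlinear Schrödinger equation on $\mathbb R^3$*, Comm. Pure Appl. Math. 57 (2004).

[HKM] T. Hughes, T. Kato, J. Marsden, *Well-posed quasi-linear second-order hyperbolic systems with applications to nonlinear elastodynamics and general relativity*, Arch. Rational Mech. Anal. 63 (1977).

[IPT] M. Ifrim, B. Pineau, D. Tataru, *Rough global solutions for 3D gravity waves with nonlocalized data*, arXiv:2611.36584.

[IT] M. Ifrim, D. Tataru, *Global solutions for cubic quasilinear Schrödinger flows in two and higher dimensions*, arXiv:2404.09970.

[KT] M. Keel, T. Tao, *Endpoint Strichartz estimates*, Amer. J. Math. 120 (1998).

[L1] H. Lindblad, *Counterexamples to local existence for quasilinear wave equations*, Math. Res. Lett. 5 (1998).

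[L2] H. Lindblad, *A remark on global existence for small initial data of the minimal surface equation in Minkowskian space time*, Proc. Amer. Math. Soc. 132 (2004).

[MR] G. Moschidis, I. Rodnianski, *On well-posedness for the timelike minimal surface equation*, arXiv:2504.01244.

[PV] F. Planchon, L. Vega, *Bilinear virial identities and applications*, Ann. Sci. Éc. Norm. Supér. 42 (2009).

[ST] H. Smith, D. Tataru, *Sharp local well-posedness results for the nonlinear wave equation*, Ann. of Math. 162 (2005).

[SZZ] J. Shao, Z. Zhang, Y. Zhou, *Global well-posedness in the critical Besov space of the skew mean curvature flow in $\mathbb R^d$: $d\ge3$*, arXiv:2611.39286.

[T] T. Tao, *Global regularity of wave maps I: small critical Sobolev norm in high dimension*, Int. Math. Res. Not. (2001).

[To] T. Toro, *Geometric conditions and existence of bi-Lipschitz parameterizations*, Duke Math. J. 77 (1995).

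[WZ] S. Wang, Y. Zhou, *Global well-posedness for radial extremal hypersurface equation in (1+3)-dimensional Minkowski space-time in critical Sobolev space*, arXiv:2212.08828.
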